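\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ex}{\mathsf e}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

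\begin{document}

\title[Bethe ansatz for the delta gas on a circle]
{Schubert cells and completeness of the Bethe ansatz\\ for the delta gas on a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bethe ansatz is complete for $N$ quantum particles on a
circle with pair delta interaction, for every permutation symmetry and for
either sign of the coupling. The joint eigenspaces of the conserved quantities
are irreducible $S_N$-modules. Those of type $\la$ correspond bijectively to
the points where an explicit family of spaces of quasi-exponentials meets the
Schubert cell of $\la$, and this intersection is transversal.

The result covers the Gaudin--Yang Fermi gas, its multicomponent versions, and
the attractive Lieb--Liniger gas. For repulsive coupling, the momenta of every
state are shown to be real and distinct.
\end{abstract}

\maketitle

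\section{Introduction}

One of the basic models solved by the Bethe ansatz is the system of $N$
particles on a circle of length $L$ with the Hamiltonian
\begin{equation}\label{H}
H=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+2c\sum_{j<l}\delta(x_j-x_l).
\end{equation}
Lieb and Liniger \cite{LL} treated bosons, Gaudin \cite{Ga} and Yang \cite{Y}
fermions of spin $1/2$, and Sutherland \cite{S} wave functions of arbitrary
symmetry. In each case eigenfunctions are produced from solutions of a system
of transcendental equations. The completeness problem asks whether all
eigenfunctions arise in this way, and which solutions have to be counted.

For bosons with $c>0$ the problem was solved by Dorlas \cite{D}, whose theorem
was extended to other root systems by Emsiz \cite{E}. These proofs rely on the
convex function of Yang and Yang \cite{YY}. For bosons on the line, the
Plancherel formula is known for both signs of $c$, see \cite{HO}. Bethe
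equations for general vector-valued periodic problems are derived in
\cite{EOS2}. As far as we know, completeness on the circle has remained open
for bosons with $c<0$, and for mixed symmetry types with either sign of $c$.
In these cases the Bethe roots are complex and may collide, and the convexity
argument does not apply.

In this paper we solve the problem for all real $c\ne0$ and all symmetry
types. To momenta $k_1,\dots,k_N$ we attach the space $G_k$ spanned by the
functions
\[
e^{k_jt}\bigl(e^{\I(k_jL-ct)}-1\bigr),\qquad j=1,\dots,N,
\]
with the usual confluence if some momenta coincide. The Wronskian of $G_k$
vanishes at $t=0$ to order at most $N$. We show that a Bethe eigenfunction with
momenta $k$ exists exactly when the order is $N$, and that these eigenfunctions
span the Hilbert space, see Theorem~\ref{complete} and Lemma~\ref{wr}. For such
$k$, the orders of vanishing of elements of $G_k$ at $t=0$ define a partition
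$\la$ of $N$. The eigenfunctions with momenta $k$ form one copy of the
irreducible $S_N$-module labeled by $\la$, see Theorems~\ref{irred}
and~\ref{type}. Thus no state is missed, no solution is spurious, and the
momenta determine the state up to symmetry. For $c>0$ the momenta are real and
distinct, see Theorem~\ref{rep}.

The plan of the proof comes from the work of Mukhin, Tarasov and Varchenko
\cite{MTV1} on the Gaudin model. They match the spectrum of a commutative
algebra with an intersection of Schubert cells, first for generic parameters
and then by specialization. An algebraic argument bounds the eigenspaces, and
self-adjointness converts this bound into simplicity of the spectrum and
transversality of the intersection. For further finite-dimensional applications
of these ideas see \cite{MTV2}, \cite{BGW}, \cite{KP}.

We carry out this plan in an infinite-dimensional Hilbert space. The generic
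parameters are twists in the boundary conditions. The Bethe equations are
written as $N$ entire equations on $\C^N/S_N$, so their solutions are conserved
under deformation, and an a priori estimate prevents solutions of bounded
energy from escaping to infinity. The bound on eigenspaces comes from the
relations of the rational Cherednik algebra.

Several other ingredients are borrowed. The integral-reflection operators are
those of Gutkin \cite{Gu} and of Emsiz, Opdam and Stokman \cite{EOS1},
\cite{EOS2}, who also found the connection with Cherednik algebras.
Continuation in $c$ from the free gas is used in \cite{D}. Our Bethe equations
fix the values of the rational Ruijsenaars--Schneider Hamiltonians \cite{RS}.
For spin chains such a description of the spectrum is known as the
quantum-classical duality, see \cite{MTV3}, \cite{GZZ}. The proof of
Theorem~\ref{irred} combines a trace argument of Etingof and Ginzburg \cite{EG}
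with a lowest weight argument as in \cite{Go}. The relation between
Calogero--Moser matrices, modules over Cherednik algebras and Schubert cells
goes back to Wilson \cite{W} and Bellamy \cite{B}. We prove directly the
versions of these facts that we need.

In Section~\ref{sec2} we define Bethe functions and describe them by means of
the affine symmetric group. The Bethe equations and the spaces $G_k$ are
studied in Section~\ref{sec3}. The main results, Theorems~\ref{complete},
\ref{irred} and~\ref{type}, are proved in Section~\ref{sec4}.
Section~\ref{sec5} contains applications.

\section{Bethe functions and the affine symmetric group}\label{sec2}

\subsection{The Hamiltonian}
Fix $N\ge2$ and $L>0$. Let $\cP=\R\times(S^1)^N$, where $S^1\subset\C$ is the
unit circle. We write its points as $p=(c,\theta)$ and always set
\[
\eta=\I c .
\]
Let $\epsilon_1,\dots,\epsilon_N$ be the standard basis of $\R^N$, and let
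$(\tau_j\psi)(x)=\psi(x+L\epsilon_j)$. Denote by $\cH_\theta$ the space of
locally square integrable functions on $\R^N$ such that
$\tau_j\psi=\theta_j\psi$ for all $j$, with the norm of $L^2([0,L]^N)$. The
periodic case is $\theta=\mathbf1=(1,\dots,1)$.

The Hamiltonian $H_p$ is the self-adjoint operator on $\cH_\theta$ given by the
form
\[
\int_{[0,L]^N}\Bigl(|\nabla\psi|^2+2c\sum_{j<l}\delta(x_j-x_l)\,|\psi|^2\Bigr)dx,
\qquad \psi\in\cH_\theta\cap H^1_{\rm loc}(\R^N).
\]
By the trace inequality the delta terms have relative form bound zero. Hence
$H_p$ is bounded below and has compact resolvent. We use two standard facts.
\begin{enumerate}
\item[(a)] The eigenvalues $E_1(p)\le E_2(p)\le\dots$, listed with
multiplicities, are continuous on $\cP$. This follows from the min-max
principle, after the twist is removed by multiplication by a plane wave.
\item[(b)] For fixed $\theta$, the eigenvalues with multiplicities can be
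listed as real analytic functions of $c\in\R$, see
\cite[Ch.~VII, Theorem~3.9 and Remark~4.22]{K}.
\end{enumerate}
The stabilizer $\Gamma_\theta\subset S_N$ of $\theta$ acts on $\cH_\theta$ by
permuting the variables and commutes with $H_p$.

\subsection{Bethe functions}
Let $\cS=\C^N/S_N$. We identify a multiset $k=\{k_1,\dots,k_N\}\in\cS$ with the
polynomial $P(u)=\prod_j(u-k_j)$, so that $\cS\simeq\C^N$. Set
$E(k)=\sum_jk_j^2$.

Let $Y_j=-\I\,\partial/\partial x_j$. Denote by $\cE_k$ the space of smooth
functions $f$ on $\R^N$ such that $q(Y)f=q(k)f$ for all symmetric polynomials
$q$. The pairing
\[
\langle q,f\rangle=(q(Y)f)(0)
\]
identifies $\cE_k$ with the dual of the quotient of $\C[u_1,\dots,u_N]$ by the
ideal generated by the elements $q-q(k)$ with $q$ symmetric. Since
$\C[u_1,\dots,u_N]$ is free of rank $N!$ over the symmetric polynomials, the
spaces $\cE_k$ form a holomorphic vector bundle of rank $N!$ over $\cS$. They
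consist of exponential polynomials, and their sum over all $k$ is direct. If
the entries of $k$ are distinct, then $\cE_k$ has the basis
$\ex_\ka(x)=e^{\I\ka\cdot x}$, where $\ka$ runs over the orderings of $k$.

The connected components of the complement of the hyperplanes
$x_j-x_l\in L\Z$, $j\ne l$, are called \emph{alcoves}. Denote by $B_k(p)$ the
space of functions in the domain of $H_p$ that coincide on each alcove with
some element of $\cE_k$. We call them \emph{Bethe functions with momenta $k$}.
They are the joint eigenfunctions of the conserved quantities $\sum_jY_j^r$,
applied alcove by alcove.

The operator $H_p$ acts on $B_k(p)$ as the scalar $E(k)$, and the sum of the
spaces $B_k(p)$ is direct. In particular, for each eigenvalue of $H_p$ there
are only finitely many $k$ of that energy with $B_k(p)\ne0$.

\subsection{Integral-reflection operators}
Let $s_j$ interchange $x_j$ and $x_{j+1}$, and let
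\[
(\om f)(x)=f(x_2,\dots,x_N,x_1+L).
\]
The operators $s_1,\dots,s_{N-1},\om$ generate the extended affine symmetric
group $\tW=S_N\ltimes\Z^N$. We have $\tau_1=\om s_{N-1}\cdots s_1$ and
$\tau_{j+1}=s_j\tau_js_j$. The group $\tW$ permutes the alcoves transitively,
and the stabilizer of
\[
\cA=\{x_1<x_2<\dots<x_N<x_1+L\}
\]
is generated by $\om$. Following \cite{Gu}, \cite{EOS1}, set
\[
(\si_jf)(x)=(s_jf)(x)+c\int_0^{x_{j+1}-x_j}
f\bigl(x+t(\epsilon_j-\epsilon_{j+1})\bigr)\,dt .
\]
Then
\begin{equation}\label{exp}
\si_j\ex_\ka=\ex_{s_j\ka}+\eta\,\frac{\ex_\ka-\ex_{s_j\ka}}{\ka_j-\ka_{j+1}},
\qquad
\om\,\ex_\ka=e^{\I\ka_NL}\,\ex_{(\ka_N,\ka_1,\dots,\ka_{N-1})}.
\end{equation}

\begin{lem}\label{rho}
The assignment $s_j\mapsto\si_j$, $\om\mapsto\om$ defines a representation
$\rho$ of $\tW$ on $\cE_k$, holomorphic in $k$ and $c$. Moreover,
\begin{equation}\label{hecke}
\si_jY_j=Y_{j+1}\si_j+\eta,\qquad \si_jY_{j+1}=Y_j\si_j-\eta,\qquad
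\si_jY_l=Y_l\si_j\quad(l\ne j,j+1),
\end{equation}
and $\om Y_j=Y_{j+1}\om$, where $Y_{N+1}=Y_1$.
\end{lem}
\begin{proof}
By \eqref{exp} and continuity in $k$, the operators preserve $\cE_k$ and
satisfy the stated relations with the $Y_l$. The transpose of $\si_j$ acts on
polynomials by
\begin{equation}\label{transpose}
\si_j^*q=s_jq+\eta\,\frac{q-s_jq}{u_j-u_{j+1}} .
\end{equation}
This is the polynomial representation of the degenerate affine Hecke algebra,
so the $\si_j$ satisfy the relations of $S_N$. The remaining defining relations
of $\tW$ require that $\om\si_j\om^{-1}=\si_{j+1}$ for $j\le N-2$ and that
$\om^N$ commute with the $\si_j$. Both are clear from the definition of
$\si_j$.
\end{proof}

Set $X_j=\rho(\tau_j)$ and
\[
K_k(p)=\{f\in\cE_k\ |\ X_jf=\theta_jf,\ j=1,\dots,N\}.
\]
For $f\in\cE_k$ define a function $Tf$ on the union of the alcoves by
\[
(g\,Tf)|_{\cA}=(\rho(g)f)|_{\cA},\qquad g\in\tW .
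\]
This is consistent because $\rho(\om)=\om$. The map $T$ is injective, and
$T\rho(g)=gT$.

\begin{lem}\label{T}
The map $T$ embeds $K_k(p)$ into $B_k(p)$.
\end{lem}
\begin{proof}
Let $\partial=\partial/\partial x_{j+1}-\partial/\partial x_j$. On the wall
$x_j=x_{j+1}$ we have $\si_jf=f$ and $\partial(\si_jf)=-\partial f+2cf$. Hence
$\psi=Tf$ is continuous across this facet of $\cA$, and $\partial\psi$ jumps
there by $2c\psi$. By equivariance the corresponding statement holds on every
facet of every alcove. On each alcove $\psi$ coincides with an element of
$\cE_k$. If $f\in K_k(p)$, then $\psi\in\cH_\theta$, and Green's formula shows
that $\psi$ is in the domain of $H_p$ and $H_p\psi=E(k)\psi$.
\end{proof}

\subsection{Cherednik relations}
Let $\si_{jl}$ be the image under $\rho$ of the transposition $(j\,l)$. The
operator $y_1=X_1^{-1}Y_1$ commutes with $\si_2,\dots,\si_{N-1}$. Set
$y_j=\si_{1j}y_1\si_{1j}$. Conjugation by $\rho(S_N)$ permutes the $y_j$ in the
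same way as the $X_j$. The next lemma is the passage from the trigonometric to
the rational Cherednik algebra, cf.~\cite{Su}.

\begin{lem}\label{cher}
We have
\begin{equation}\label{yX}
[y_j,X_l]=\eta\,\si_{jl}\quad(j\ne l),\qquad
[y_j,X_j]=-\eta\sum_{l\ne j}\si_{jl}.
\end{equation}
\end{lem}
\begin{proof}
Move $Y_1$ and $Y_2$ through $X_1=\om\si_{N-1}\cdots\si_1$ using
Lemma~\ref{rho}. This gives
\begin{equation}\label{XY}
X_1Y_1=Y_1X_1+\eta X_1\sum_{l\ge2}\si_{1l},\qquad X_1Y_2=Y_2X_1-\eta X_1\si_1 .
\end{equation}
The first formula computes $[y_1,X_1]$. By the second,
\[
X_2Y_1=\si_1X_1(Y_2\si_1+\eta)=\si_1Y_2X_1\si_1=Y_1X_2-\eta X_1\si_1 ,
\]
so $[y_1,X_2]=\eta\si_{12}$. The other relations follow by conjugation.
\end{proof}

For $a\in\C$ introduce the shifted Dunkl--Opdam elements, cf.~\cite{DO},
\begin{equation}\label{Z}
Z_j(a)=Y_j-ay_j=(X_j-a)y_j-\eta\sum_{l<j}\si_{lj}.
\end{equation}
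The second expression follows from $Y_{j+1}=\si_jY_j\si_j-\eta\si_j$.

\begin{lem}\label{scalar}
The operators $Z_1(a),\dots,Z_N(a)$ commute. Symmetric polynomials in the
$Z_j(a)$, and symmetric polynomials in the $X_j$, act on $\cE_k$ as scalars.
\end{lem}
\begin{proof}
By \eqref{yX}, $[Z_1(a),Z_2(a)]=(X_1-a)(X_2-a)[y_1,y_2]$. The left side
vanishes for $a=0$. Hence $[y_1,y_2]=0$, and the left side vanishes for all
$a$. Also $Z_1(a)$ commutes with $\si_2,\dots,\si_{N-1}$, and
$Z_{j+1}(a)=\si_jZ_j(a)\si_j-\eta\si_j$. These are defining relations of the
degenerate affine Hecke algebra. So the $Z_j(a)$ commute, and symmetric
polynomials in them commute with $\rho(S_N)$.

Suppose that no difference $k_j-k_l$, $j\neq l$, equals $0$ or $\pm\eta$. Then
the $Y_j$ have simple joint spectrum on $\cE_k$, and by \eqref{exp} the space
$\cE_k$ is irreducible under the $Y_j$ and $\rho(S_N)$. For small $a$ it is
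irreducible under the $Z_j(a)$ and $\rho(S_N)$ as well. Relations \eqref{yX}
give $[y_1,\sum_lX_l^m]=0$, so symmetric polynomials in the $X_j$ commute with
$\rho(S_N)$ and with all $Y_j$. Schur's lemma proves the claim for such $k$ and
$a$. The general case follows by analyticity.
\end{proof}

\section{Bethe equations and Schubert cells}\label{sec3}

\subsection{Bethe equations}
Let $V=\C[u]/(P)$. We represent its elements by polynomials of degree less than
$N$. Entire functions of $u$ also have well-defined classes in $V$. Let
$\ell\in V^*$ be the coefficient of $u^{N-1}$. The form $\ell(QQ')$ on $V$ is
nondegenerate. Define operators $X,Y$ on $V$ by
\[
XQ=e^{\I Lu}\,Q(u-\eta)\bmod P,\qquad YQ=uQ\bmod P,\qquad \deg Q<N .
\]
The operator $X$ is invertible. Since $uQ=YQ+\ell(Q)P$, we have
\begin{equation}\label{rank}
(Y-\eta)XQ-XYQ=\ell(Q)\,P^\sharp,\qquad P^\sharp=e^{\I Lu}P(u-\eta)\bmod P .
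\end{equation}

Write $\det(z-X)=\sum_{r=0}^N(-1)^rD_r(k)z^{N-r}$. The functions $D_r$ are
entire in $(k,c)$. For distinct $k_j$, evaluation at the points $k_j$ and the
Vandermonde formula give
\begin{equation}\label{Dr}
D_r(k)=\sum_{|J|=r}\ \prod_{j\in J}e^{\I k_jL}
\prod_{j\in J,\ l\notin J}\frac{k_j-k_l-\I c}{k_j-k_l}\,.
\end{equation}
By the \emph{Bethe equations} we mean the $N$ equations on $k\in\cS$ contained
in the identity
\begin{equation}\label{BE}
\det(z-X)=\prod_{j=1}^N(z-\theta_j).
\end{equation}
Denote the set of solutions by $\Sigma(p)$.

\begin{lem}\label{V}
Let $V'\subset\cE_k$ be the subspace fixed by $\si_2,\dots,\si_{N-1}$. There is
an isomorphism $V'\simeq V$ that takes $X_1,Y_1$ to $X,Y$. The
$\rho(S_N)$-invariants in $\cE_k$ form a line. If $c\ne0$, this line
corresponds to the polynomial $P(u+\eta)-P(u)$.
\end{lem}
\begin{proof}
The operators \eqref{transpose} are linear over the symmetric polynomials, and
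$\si_j^*q=q$ if and only if $s_jq=q$. By averaging, $V'$ is dual to
$\C[u_1]/(P)$. In the same way, the $\rho(S_N)$-invariants form a line on which
the invariant functional $f\mapsto f(0)$ is nonzero. Identify $Q\in V$ with the
element $f\in V'$ such that $(Y_1^mf)(0)=\ell(u^mQ)$ for all $m$. Then $Y_1$
becomes $Y$.

Let $\pi$ be the projector onto the $\rho(S_N)$-invariants. On $V'$ we have
$\sum_{l\ge2}\si_{1l}=N\pi-1$, so \eqref{XY} reads
\begin{equation}\label{proj}
X_1Y_1-(Y_1-\eta)X_1=N\eta\,X_1\pi .
\end{equation}
The kernel of $\pi$ on $V'$ is the kernel of $\ell$. Hence
$X_1u^{m+1}=(u-\eta)X_1u^m$ for $m<N-1$, that is, $X_1Q=bQ(u-\eta)$ for some
$b\in V$.

The operator $e^{-\I LY_1}X_1=s_1\cdots s_{N-1}\si_{N-1}\cdots\si_1$ preserves
the value of a function at $0$. Therefore
$\ell\bigl(e^{-\I Lu}bQ(u-\eta)\bigr)=\ell(Q)=\ell\bigl(Q(u-\eta)\bigr)$
whenever $\deg Q<N$. This gives $b=e^{\I Lu}$, so $X_1$ becomes $X$.

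If $c\ne0$, then \eqref{rank} and \eqref{proj} show that the image of $\pi$ is
spanned by $X^{-1}P^\sharp=P(u)-P(u+\eta)$.
\end{proof}

\begin{prop}\label{char}
On $\cE_k$ we have
\[
\prod_{j=1}^N(z-X_j)=\det(z-X),\qquad
\prod_{j=1}^N\bigl(z-Z_j(a)\bigr)=\det\bigl(z-(1-aX^{-1})Y\bigr).
\]
Consequently, $K_k(p)\ne0$ if and only if $k\in\Sigma(p)$.
\end{prop}
\begin{proof}
By Lemma~\ref{scalar}, the left sides are scalar monic polynomials of degree
$N$. They annihilate $X_1$ and $Z_1(a)$, which act on $V'\simeq V$ as $X$ and
$(1-aX^{-1})Y$. Each of these two operators has $N$ distinct eigenvalues on a
nonempty open set of $(k,a)$. For the first, take real $k_j$ far apart with
distinct $e^{\I k_jL}$ and use \eqref{Dr}. For the second, take distinct $k_j$
and small $a$. The identities hold on these open sets, hence everywhere.

By the first identity, every joint eigenvalue of $X_1,\dots,X_N$ is an ordering
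of the roots of $\det(z-X)$. All orderings occur, since $\rho(S_N)$ permutes
the $X_j$.
\end{proof}

\subsection{Solutions in families}

\begin{lem}\label{proper}
If $p$ stays in a compact subset of $\cP$ and $E(k)$ stays bounded, then the
solutions $k\in\Sigma(p)$ stay in a bounded subset of $\cS$.
\end{lem}
\begin{proof}
Since $\sum_j(\re k_j)^2=\re E(k)+\sum_j(\im k_j)^2$, it suffices to bound the
numbers $h_j=-\im k_j$. Order them so that $h_1\ge\dots\ge h_N$. Their sum is
zero, because $|D_N(k)|=1$. So it suffices to bound the largest gap
$g=h_r-h_{r+1}$. Set
\[
h=h_1+\dots+h_r=\frac1N\sum_{j\le r<l}(h_j-h_l)\ \ge\ \frac g2\,.
\]
Let $t(k)$ be the term of \eqref{Dr} with $J=\{1,\dots,r\}$. If $g$ is large,
then $|t(k)|\ge e^{Lh}/2$, and $D_r-t$ is holomorphic on the disc
$k+\zeta\,(1,2,\dots,N)$, $|\zeta|\le2$.

Each of the $N(N-1)/2$ differences of coordinates vanishes at one value of
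$\zeta$. Hence there is a circle $|\zeta|=R$, $1\le R\le2$, on which all these
differences have modulus at least $N^{-2}$. On this circle every other term of
\eqref{Dr} is $O(e^{L(h-g)})$, with a constant depending only on $N$, $L$ and a
bound for $|c|$. By the maximum principle,
\[
2^N\ \ge\ |D_r(k)|\ \ge\ e^{Lh}\bigl(1/2-Ce^{-Lg}\bigr)
\]
for such a constant $C$. Thus $g$ is bounded.
\end{proof}

By Lemma~\ref{T} and Proposition~\ref{char}, every $k\in\Sigma(p)$ carries a
nonzero Bethe function. So $E(k)$ is an eigenvalue of $H_p$, and each
eigenvalue comes from finitely many solutions. It follows that all solutions
are isolated. Denote by $m(k)$ the multiplicity of $k$ as a solution of
\eqref{BE}, that is, the dimension of its local algebra.

\begin{lem}\label{local}
Let $k^0\in\Sigma(p^0)$, and let $U$ be a small ball around $k^0$. For all
$p\in\cP$ in a neighborhood of $p^0$, the set $U\cap\Sigma(p)$ consists of
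$m(k^0)$ points counted with multiplicities, and the polynomial
\[
\prod_{k\in U\cap\Sigma(p)}\bigl(z-E(k)\bigr)^{m(k)}
\]
is real analytic in $p$. For $p$ in an open dense subset of this neighborhood,
each of these points has multiplicity one and distinct entries.
\end{lem}
\begin{proof}
Since $k^0$ is isolated, the holomorphic map $(k,c)\mapsto(D_1,\dots,D_N,c)$ is
a branched covering of degree $m(k^0)$ near $(k^0,c^0)$. This gives the first
two claims. The images of the critical locus and of the locus of repeated
entries are proper analytic subsets. Their preimages in the space of complex
$(c,\theta)$ are proper as well, since passing from $\theta$ to its elementary
symmetric functions is an open map. Finally, a nonzero holomorphic function
cannot vanish on an open piece of $\R\times(S^1)^N$.
\end{proof}

\subsection{The spaces $G_k$}\label{Gk}
Assume that $c\ne0$. Define $\beta:\C[u]\to V$ by
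\begin{equation}\label{beta}
\beta(Q)=e^{\I Lu}Q(u-\eta)-Q(u)\bmod P .
\end{equation}
Let $G_k$ be the space of the functions
\[
g_\varphi(t)=\varphi\bigl(e^{ut}(e^{\I Lu-\eta t}-1)\bigr),\qquad\varphi\in V^*.
\]
For distinct $k_j$ this is the space described in the introduction. We have
$g_\varphi^{(m)}(0)=\varphi(\beta(u^m))$ for all $m$. For $m<N$ we also have
$g_\varphi^{(m)}(t)=\varphi\bigl(e^{tY}(e^{-\eta t}X-1)u^m\bigr)$. So the
Wronskian of the functions corresponding to the basis dual to
$1,u,\dots,u^{N-1}$ equals
\begin{equation}\label{Wr}
e^{t(k_1+\dots+k_N)}\det\bigl(e^{-\eta t}X-1\bigr).
\end{equation}
It is not identically zero, hence $\dim G_k=N$.

Write the orders of vanishing at $t=0$ of the nonzero elements of $G_k$ as
\[
d_j=\la_j+N-j,\qquad j=1,\dots,N,
\]
where $\la=\la(k)$ is a partition. The Wronskian vanishes at $t=0$ to order
$|\la|$. Formula \eqref{Wr} now gives the following statement.

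\begin{lem}\label{wr}
The number $|\la(k)|$ is the algebraic multiplicity of $1$ as an eigenvalue of
$X$. Thus $|\la(k)|\le N$, with equality if and only if
$k\in\Sigma(c,\mathbf1)$. \qed
\end{lem}

In particular $d_j<2N$. So $k\mapsto G_k\bmod t^{2N}$ is a holomorphic map
\[
\gamma:\cS\to\Gr(N,2N)
\]
to the Grassmannian of $N$-dimensional subspaces of $\C[t]/(t^{2N})$. Let
$\Omega_\la$ be the Schubert cell of subspaces with orders of vanishing
$\la_j+N-j$. Its codimension is $|\la|$, and $\Sigma(c,\mathbf1)$ is the
disjoint union of the sets $\gamma^{-1}(\Omega_\la)$ with $|\la|=N$.

Recall that the content of the box in row $j$ and column $l$ is $l-j$.

\begin{prop}\label{content}
If $|\la(k)|=N$, then the eigenvalues of $\eta^{-1}(1-X^{-1})Y$, with
multiplicities, are the contents of the boxes of $\la(k)$.
\end{prop}
\begin{proof}
Let $n_r$ be the number of boxes of content $r$. Since $\sum_rn_r=N$, it
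suffices to show that $r\eta$ is an eigenvalue of $(1-X^{-1})Y$ of multiplicity
at least $n_r$.

Let $0\le r<N$. On polynomials of degree less than $N-r$, the rank of $\beta$
is the number of $j$ with $d_j<N-r$. So its kernel there has dimension
$n_{-r}$. Let $Q$ be in this kernel. For $\deg q\le r$ we have
$X(qQ)=q(u-\eta)Q$. Taking $q=u(u+\eta)\cdots(u+(r-1)\eta)$, we obtain
\[
Y(1-X^{-1})(qQ)=u\bigl(q(u)-q(u+\eta)\bigr)Q=-r\eta\,qQ .
\]
The operators $Y(1-X^{-1})$ and $(1-X^{-1})Y$ have the same characteristic
polynomial. This settles the contents $-r\le0$.

Let $r>0$. The functionals $\varphi$ such that $g_\varphi$ vanishes to order at
least $N+r$ form a space of dimension $n_r$. Such a functional kills $\beta(Q)$
for $\deg Q<N+r$. Taking $\deg Q<N$ gives $\varphi X=\varphi$. Taking $Q=u^mP$
gives $\varphi\bigl((Y-\eta)^mP^\sharp\bigr)=0$ for $m<r$. By \eqref{rank} and
induction on the degree,
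\[
\varphi\,q(Y)X=\varphi\,q(Y+\eta)\qquad\text{for }\deg q\le r .
\]
For $q=u(u-\eta)\cdots(u-(r-1)\eta)$ this gives
\[
\varphi\,q(Y)(1-X^{-1})Y=r\eta\,\varphi\,q(Y),\qquad
\varphi\,q(Y)(X-1)^r=r!\,\eta^r\varphi .
\]
By the first formula, $\varphi\,q(Y)$ is a left eigenvector with eigenvalue
$r\eta$. By the second, it determines $\varphi$.
\end{proof}

\section{Three theorems}\label{sec4}

\subsection{Generic parameters}
Call $p\in\cP$ \emph{good} if every eigenvalue of $H_p$ is simple and equals
$E(k)$ for some $k\in\Sigma(p)$. For good $p$ this solution $k$ is unique, and
the eigenline is $TK_k(p)$.

\begin{lem}\label{generic}
Good parameters are dense in $\cP$.
\end{lem}
\begin{proof}
Write $\theta_j=e^{\I\alpha_j}$. The eigenvalues at $c=0$ are
$|2\pi\nu+\alpha|^2/L^2$, $\nu\in\Z^N$. They are distinct for $\alpha$ outside
a countable union of hyperplanes. Fix such an $\alpha$, and let
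$\varepsilon_\nu(c)$ be the analytic functions from fact (b) with these values
at $c=0$. For $c$ outside a countable set, the numbers $\varepsilon_\nu(c)$ are
distinct. It remains to show that each set
\[
C_\nu=\{c\in\R\ |\ \varepsilon_\nu(c)=E(k)\ \text{for some }k\in\Sigma(c,\theta)\}
\]
equals $\R$.

The point $(2\pi\nu+\alpha)/L$ is a solution at $c=0$. By Lemma~\ref{local},
there is a solution close to it for all small $c$. Its energy is an eigenvalue
close to $\varepsilon_\nu(0)$, hence equals $\varepsilon_\nu(c)$. So $C_\nu$
contains a neighborhood of $0$.

Let $c^0\in\R$. Let $\Phi(c,z)$ be the product of the polynomials of
Lemma~\ref{local} over the finitely many $k^0\in\Sigma(c^0,\theta)$ with
$E(k^0)=\varepsilon_\nu(c^0)$. By Lemma~\ref{proper}, for $c$ near $c^0$ every
solution of energy $\varepsilon_\nu(c)$ is close to one of these $k^0$. Hence
near $c^0$ the set $C_\nu$ is the zero set of the analytic function
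$\Phi(c,\varepsilon_\nu(c))$. The interior of $C_\nu$ is therefore closed, and
$C_\nu=\R$.
\end{proof}

\subsection{Completeness}

\begin{thm}\label{complete}
For every $p\in\cP$ we have an orthogonal Hilbert space decomposition
\[
\cH_\theta=\bigoplus_{k\in\Sigma(p)}B_k(p).
\]
If $k\in\Sigma(p)$, then $B_k(p)=TK_k(p)$, this space has dimension $m(k)$, and
the multiset $k$ is stable under complex conjugation. If $k\notin\Sigma(p)$,
then $B_k(p)=0$.
\end{thm}
\begin{proof}
Choose good parameters $p^s\to p$, $s=1,2,\dots$. The set $\Sigma(p)$ is
countable. By Lemmas~\ref{local} and~\ref{generic}, we may therefore assume
that for every $k\in\Sigma(p)$ and all large $s$ there are exactly $m(k)$
distinct points of $\Sigma(p^s)$ near $k$.

Let $k^{n,s}\in\Sigma(p^s)$ be the solution of energy $E_n(p^s)$. Choose
$f^{n,s}\in K_{k^{n,s}}(p^s)$ with $\|Tf^{n,s}\|=1$. For fixed $n$ the points
$k^{n,s}$ are bounded, by fact (a) and Lemma~\ref{proper}. The expression
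\[
\|Tf\|^2=\sum_{w\in S_N}\int_{0<x_1<\dots<x_N<L}|\rho(w)f|^2\,dx
\]
is a Hermitian metric on the bundle of the spaces $\cE_k$, continuous in
$(k,c)$. Passing to a diagonal subsequence, we obtain limits
$k^{n,s}\to k^n\in\Sigma(p)$ and $f^{n,s}\to f^n\in K_{k^n}(p)$ for all $n$.

The functions $Tf^n$ are orthonormal, and $Tf^n$ has eigenvalue $E_n(p)$ by
fact (a). The numbers $E_n(p)$ exhaust the spectrum with multiplicities, so
these functions form a basis of $\cH_\theta$. Since the sum of the spaces
$B_k(p)$ is direct, each $B_k(p)$ is spanned by the $Tf^n$ with $k^n=k$. This
proves the decomposition, and the equality $B_k(p)=TK_k(p)$ for all $k\in\cS$.

A point of $\Sigma(p^s)$ near $k$ has energy near $E(k)$, so it equals
$k^{n,s}$ with $n$ in a fixed finite set. For large $s$, these points are
therefore exactly the $k^{n,s}$ with $k^n=k$. Hence $\dim B_k(p)=m(k)$.

Formula \eqref{Dr} gives $\overline{D_r(\bar k)}=D_{N-r}(k)/D_N(k)$. Since
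$|\theta_j|=1$, the conjugate of a solution is a solution, and it has the same
real energy. For good parameters the energy determines the solution. So each
$k^{n,s}$ is stable under conjugation, and the same is true for $k^n$.
\end{proof}

\begin{rem}
By the theorem, the operators $\sum_jY_j^r$ are diagonal in an orthonormal
basis and have real eigenvalues. Their closures are commuting self-adjoint
operators, whose joint eigenspaces are the spaces $B_k(p)$.
\end{rem}

\subsection{Irreducibility of joint eigenspaces}

\begin{thm}\label{irred}
Let $c\ne0$ and $k\in\Sigma(p)$. Then $B_k(p)$ is an irreducible
$\Gamma_\theta$-module.
\end{thm}
\begin{proof}
We prove that $K=K_k(p)$ is irreducible under $\Gamma=\Gamma_\theta$, acting
through $\rho$. Let $R\subset\cE_k$ be the joint generalized eigenspace of the
$X_j$ with eigenvalues $\theta_j$. By Proposition~\ref{char}, $S_N$ permutes
the joint generalized eigenspaces transitively. Hence $\dim R=|\Gamma|$.

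Let $\xi_j$ be the restriction of $X_j-\theta_j$ to $R$. Let $y_j'$ be the
restriction of $y_j$ followed by the projection onto $R$ along the other
generalized eigenspaces. The group $\Gamma$ permutes the $\xi_j$ and the
$y_j'$. By \eqref{yX}, every commutator $[y_j',\xi_l]$ is given by an element
of $\C[\Gamma]$, and
\begin{equation}\label{yxi}
[y_j',\xi_l]=\eta\,\si_{jl}\qquad\text{if }j\ne l\text{ and }\theta_j=\theta_l .
\end{equation}
Let $R_m\subset R$ be the subspace killed by all monomials of degree $m+1$ in
the $\xi_j$. This is an exhaustive $\Gamma$-stable filtration with $R_0=K$. We
have $\xi_jR_m\subset R_{m-1}$, and the commutation relations give
$y_j'R_m\subset R_{m+1}$. So $\xi_j$ and $y_j'$ induce operators of degrees
$-1$ and $1$ on $\gr R$ that satisfy the same relations.

Let $K'\subset K$ be a nonzero $\Gamma$-submodule. Let $R'\subset\gr R$ be
spanned by the images of $K'$ under all words in the $y_j'$. It is stable under
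$\Gamma$ and the $y_j'$. By induction on the length of a word, it is stable
under the $\xi_j$ too. Its component of degree zero is $K'$.

We compute the character of $R'$. Let $w\in\Gamma$, and let $C,C'$ be two
different cycles of $w$ on which $\theta$ takes the same value. The operators
$\sum_{j\in C}y_j'$ and $\sum_{l\in C'}\xi_l$ commute with $w$. Hence $w$ times
their commutator has trace zero, and \eqref{yxi} gives
\[
\sum_{j\in C,\ l\in C'}\tr_{R'}\bigl(w\,(j\,l)\bigr)=0 .
\]
The elements $w\,(j\,l)$ in this sum are conjugate in $\Gamma$, so each of them
has trace zero. Every element of $\Gamma$ other than the identity arises in
this way. Thus $R'$ is a nonzero multiple of the regular representation. Since
$\dim R=|\Gamma|$, we get $R'=\gr R$, and $K'=K$.
\end{proof}

\subsection{Symmetry type and transversality}
Denote by $M^\la$ the irreducible $S_N$-module labeled by a partition $\la$ of
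$N$, with $M^{(N)}$ the trivial module.

\begin{thm}\label{type}
Let $c\ne0$, $\theta=\mathbf1$ and $|\la|=N$. Then $B_k(p)\simeq M^\la$ if and
only if $\gamma(k)\in\Omega_\la$. The map $\gamma$ is transversal to
$\Omega_\la$.
\end{thm}
\begin{proof}
Let $k\in\Sigma(p)$. By Theorem~\ref{irred}, $K_k(p)\simeq M^\mu$ for some
$\mu$. For $f\in K_k(p)$ we have $(X_j-1)y_jf=[X_j,y_j]f$. So \eqref{yX} and
\eqref{Z} give
\[
Z_j(1)f=\eta\sum_{l>j}\si_{jl}f .
\]
The sums on the right are the Jucys--Murphy elements for the reversed order of
the indices. Hence $\prod_j(z-Z_j(1))$ acts on $K_k(p)$ as the product of the
factors $z-\eta r$, where $r$ runs over the contents of the boxes of $\mu$. By
Propositions~\ref{char} and~\ref{content}, the partitions $\mu$ and $\la(k)$
have the same multiset of contents. So $\mu=\la(k)$. Together with
Lemma~\ref{wr}, this proves the first claim.

A subspace near $\Omega_\la$ has a unique basis of the form
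\[
g_j=t^{d_j}+\sum_{m\notin\{d_1,\dots,d_N\}}a_{jm}t^m,\qquad j=1,\dots,N .
\]
Let $\nu$ be the collection of the $N$ coordinates $a_{jm}$ with $m<d_j$, and
$b$ the collection of the others. The cell is given by $\nu=0$. Let
$F(\nu,b)\in\C^N$ consist of the coefficients of $1,t,\dots,t^{N-1}$ in the
Wronskian of $g_1,\dots,g_N$. The components of $F$ are homogeneous if $a_{jm}$
has weight $d_j-m$.

Up to normalization, $F(\nu,0)$ is the Wronski map on spaces of polynomials of
degrees $d_1,\dots,d_N$. This map has finite fibers and degree $\dim M^\la$,
see \cite{MTV1}. By homogeneity it vanishes only at $\nu=0$, and its local
degree there is $\dim M^\la$. The weights of $\nu$ are positive and those of
$b$ are negative. So a rescaling that brings a small $\nu\ne0$ to the unit
sphere brings a bounded $b$ close to zero. Hence $F(\nu,b)\ne0$ for bounded $b$
and small $\nu\ne0$.

Let $\gamma(k^0)\in\Omega_\la$, and regard $\nu,b$ as functions of $k$ near
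$k^0$. The point $k^0$ is an isolated zero of $\nu$, because $\Sigma(p)$ is
discrete. Therefore the maps $k\mapsto F(\nu(k),s\,b(k))$, $0\le s\le1$, have
no other zero in a fixed neighborhood of $k^0$, and they all have the same
local degree.

For $s=1$, formula \eqref{Wr} shows that the components of this map generate
the ideal of equations \eqref{BE}. So the degree is $m(k^0)$, which equals
$\dim M^\la$ by Theorem~\ref{complete}. For $s=0$, the degree is $\dim M^\la$
times the local degree of $k\mapsto\nu(k)$. Thus the latter degree is one, and
$\nu$ is a system of local coordinates at $k^0$.
\end{proof}

\section{Applications}\label{sec5}

We now translate the results into the usual language of the Bethe ansatz.

\subsection{Repulsive coupling}

\begin{thm}\label{rep}
If $c>0$, then every $k\in\Sigma(p)$ has real and distinct entries.
Consequently, $\cH_\theta$ has an orthonormal basis of eigenfunctions, each of
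which is on every alcove a linear combination of the plane waves
$e^{\I\ka\cdot x}$, with $\ka$ running over the orderings of $N$ distinct real
momenta.
\end{thm}
\begin{proof}
By Lemma~\ref{local}, every solution is a limit of solutions with distinct
entries at nearby parameters. So it suffices to show that distinct entries are
real, and are separated by a positive constant that is locally uniform in $p$.

Let $k\in\Sigma(p)$ have distinct entries, and let $0\ne f\in K_k(p)$. Write
$\rho(g)f=\sum_\ka A_\ka(g)\,\ex_\ka$. Each $A_\ka$ belongs to the space of
functions $A$ on $\tW$ with $A(g\tau_j)=\theta_jA(g)$, which we equip with the
norm given by $\|A\|^2=\sum_{w\in S_N}|A(w)|^2$. The operators
$(\hat hA)(g)=A(hg)$, $h\in\tW$, are unitary. Formulas \eqref{exp} give Yang's
relations
\begin{align}
(d-\eta)\,A_{s_j\ka}&=(d\,\hat s_j+\eta)\,A_\ka,\qquad d=\ka_{j+1}-\ka_j,
\label{Y1}\\
\hat\om\,A_\ka&=e^{\I\ka_1L}A_{(\ka_2,\dots,\ka_N,\ka_1)} .\label{Y2}
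\end{align}

Relation \eqref{Y1} for $s_j\ka$ reads
$(d+\eta)A_\ka=(d\,\hat s_j-\eta)A_{s_j\ka}$. If $\im d\ge0$, then
$\|d\,\hat s_j-\eta\|\le|d+\eta|$ and $d+\eta\ne0$, so
$\|A_\ka\|\le\|A_{s_j\ka}\|$. Hence the maximum of $\|A_\ka\|$ is attained at
an ordering whose first entry has the largest imaginary part. For this
ordering, \eqref{Y2} gives $|e^{\I\ka_1L}|\ge1$. So $\im k_j\le0$ for all $j$.
The imaginary parts add up to zero, hence all $k_j$ are real.

For real $d$, the operator $U_j(d)=(d\,\hat s_j+\eta)/(d-\eta)$ is unitary,
$U_j(0)=-1$, and
\begin{equation}\label{mono}
U_j(d)^{-1}U_j'(d)=-\I\,\frac{c\,(1+\hat s_j)}{d^2+c^2}\,.
\end{equation}
In particular all $A_\ka$ have the same norm, which we take to be $1$. Choose
an ordering with $\varepsilon=\ka_2-\ka_1>0$, and set
\[
U(t)=e^{\I(\ka_1+t)L}\,\hat\om^{-1}\,U_{N-1}(\ka_N-\ka_1-t)\cdots
U_2(\ka_3-\ka_1-t)\,U_1(\varepsilon-2t).
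\]
By \eqref{Y1} and \eqref{Y2}, the operator $U(0)$ fixes $A=A_\ka$, and
$U(\varepsilon)$ fixes $A'=A_{s_1\ka}=-A+O(\varepsilon)$. By \eqref{mono},
$U'(0)=\I\,U(0)\Theta$, where $\Theta$ is Hermitian and $\Theta\ge L$.
Therefore
\[
0=\bigl((U(\varepsilon)-U(0))A',A\bigr)
=-\I\varepsilon\,(\Theta A,A)+O(\varepsilon^2).
\]
The implied constant depends only on $N$, $L$ and a positive lower bound for
$c$. Hence $\varepsilon$ is bounded below as required.
\end{proof}

\subsection{Particles with spin}
From now on $\theta=\mathbf1$, and $c\ne0$ has either sign. The Hilbert space
of fermions with $n$ spin components is the antisymmetric part of
$\cH_{\mathbf1}\otimes(\C^n)^{\otimes N}$. The Lie algebra $\mathfrak{gl}_n$
acts on it and commutes with the conserved quantities.

\begin{cor}\label{fermi}
The Hilbert space of $n$-component fermions is the orthogonal sum of the joint
eigenspaces of the conserved quantities, and each of them is an irreducible
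$\mathfrak{gl}_n$-module. Let $\mu=(\mu_1,\dots,\mu_n)$ be a partition of $N$.
The joint eigenspaces of highest weight $\mu$ correspond bijectively to the
monic polynomials $P$ of degree $N$ for which there exist polynomials
$Q_1,\dots,Q_n$ such that
\begin{equation}\label{Qa}
\deg Q_a=N-\mu_a+a-1,\qquad
\frac{e^{\I Lu}\,Q_a(u-\I c)-Q_a(u)}{P(u)}\ \text{ is entire}.
\end{equation}
The momenta are the roots of $P$, and the energy is the sum of their squares.
\end{cor}
\begin{proof}
Let $\la'$ denote the conjugate partition of $\la$. By Schur--Weyl duality, the
antisymmetric part of $M^\la\otimes(\C^n)^{\otimes N}$ is irreducible of
highest weight $\la'$ if $\la'$ has at most $n$ parts, and is zero otherwise.
By Theorems~\ref{complete} and~\ref{type}, it remains to show that \eqref{Qa}
is solvable if and only if $\la(k)'=\mu$.

A number $d$ is the degree of an element of $\ker\beta$ if and only if it is
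not an order of vanishing in $G_k$. By \cite[Ch.~I, (1.7)]{M}, these degrees in
increasing order are $N-\la_a'+a-1$, $a\ge1$, where $\la=\la(k)$. This proves
one implication. Conversely, \eqref{Qa} implies $\la_a'\ge\mu_a$ for $a\le n$.
Since $|\la|\le N$ by Lemma~\ref{wr}, we get $\la'=\mu$.
\end{proof}

For $n$-component bosons, the same argument shows that the joint eigenspaces
are irreducible $\mathfrak{gl}_n$-modules, and that those of highest weight
$\mu$ correspond to the points of $\gamma^{-1}(\Omega_\mu)$.

\begin{example}
Let $n=2$ and $\mu=(N-M,M)$. The polynomial
$Q_1(u)Q_2(u-\I c)-Q_1(u-\I c)Q_2(u)$ has degree $N$ and is divisible by $P$,
so it is proportional to $P$. Write
$Q_1=\prod_{\alpha=1}^M(u-\Lambda_\alpha+\I c/2)$. Use \eqref{Qa} at $u=k_j$,
and use the proportionality at $u=\Lambda_\alpha\pm\I c/2$. This gives, with
denominators cleared, the equations of Gaudin and Yang:
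\[
e^{\I k_jL}=\prod_{\alpha=1}^M
\frac{k_j-\Lambda_\alpha+\I c/2}{k_j-\Lambda_\alpha-\I c/2}\,,\qquad
\prod_{j=1}^N\frac{\Lambda_\alpha-k_j+\I c/2}{\Lambda_\alpha-k_j-\I c/2}
=-\prod_{\alpha'=1}^M
\frac{\Lambda_\alpha-\Lambda_{\alpha'}+\I c}{\Lambda_\alpha-\Lambda_{\alpha'}-\I c}\,.
\]
Thus the multiplets of total spin $N/2-M$ correspond exactly to those solutions
of these equations that extend to a pair $Q_1,Q_2$ satisfying \eqref{Qa}. For
the Heisenberg chain, the analogous role of a second polynomial is explained in
\cite{PS}, \cite{MTV2}.
\end{example}

\subsection{The Lieb--Liniger gas}

\begin{cor}\label{bose}
For every real $c\ne0$, the space of symmetric functions in $\cH_{\mathbf1}$
has an orthogonal basis of Bethe functions, with exactly one function for each
monic polynomial $P$ of degree $N$ such that
\[
\frac{e^{\I Lu}\,P(u-\I c)+P(u+\I c)}{P(u)}\ \text{ is entire}.
\]
\end{cor}
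\begin{proof}
By Theorem~\ref{complete}, $B_k(p)$ contains a nonzero symmetric function if
and only if $X_1$ acts as the identity on the $\rho(S_N)$-invariant line of
$\cE_k$. By Lemma~\ref{V}, this means that $X$ fixes $P(u+\eta)-P(u)$, which is
the stated condition.
\end{proof}

If the roots of $P$ are simple, this condition is the system of Lieb--Liniger
equations. For $c>0$ the corollary recovers the theorem of Dorlas. For $c<0$,
multiple roots do occur and have to be included.

\begin{example}
Let $N=2$ and $c=-4/L$. The polynomial $P=(u-\pi/L)^2$ satisfies the condition
of Corollary~\ref{bose}. On the alcove $\cA$, the corresponding eigenfunction
is $e^{\I\pi(x_1+x_2)/L}\,(x_2-x_1-L/2)$.
\end{example}

\begin{thebibliography}{MTV3}
\frenchspacing

\bibitem[B]{B} G.~Bellamy, \emph{Rational Cherednik algebras and Schubert
cells}, Algebr. Represent. Theory \textbf{22} (2019), 1533--1567.

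\bibitem[BGW]{BGW} A.~Brochier, I.~Gordon, N.~White, \emph{Gaudin algebras, RSK
and Calogero--Moser cells in type A}, arXiv:2012.10177.

\bibitem[D]{D} T.\,C.~Dorlas, \emph{Orthogonality and completeness of the Bethe
ansatz eigenstates of the nonlinear Schroedinger model}, Comm. Math. Phys.
\textbf{154} (1993), 347--376.

\bibitem[DO]{DO} C.\,F.~Dunkl, E.\,M.~Opdam, \emph{Dunkl operators for complex
reflection groups}, Proc. London Math. Soc. \textbf{86} (2003), 70--108.

\bibitem[E]{E} E.~Emsiz, \emph{Completeness of the Bethe ansatz on Weyl
alcoves}, Lett. Math. Phys. \textbf{91} (2010), 61--70.

\bibitem[EOS1]{EOS1} E.~Emsiz, E.\,M.~Opdam, J.\,V.~Stokman, \emph{Periodic
integrable systems with delta-potentials}, Comm. Math. Phys. \textbf{264}
(2006), 191--225.

\bibitem[EOS2]{EOS2} E.~Emsiz, E.\,M.~Opdam, J.\,V.~Stokman,
\emph{Trigonometric Cherednik algebra at critical level and quantum many-body
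problems}, Selecta Math. (N.S.) \textbf{14} (2009), 571--605.

\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, \emph{Symplectic reflection algebras,
Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math.
\textbf{147} (2002), 243--348.

\bibitem[Ga]{Ga} M.~Gaudin, \emph{Un syst\`eme \`a une dimension de fermions en
interaction}, Phys. Lett. A \textbf{24} (1967), 55--56.

\bibitem[Go]{Go} I.~Gordon, \emph{Baby Verma modules for rational Cherednik
algebras}, Bull. London Math. Soc. \textbf{35} (2003), 321--336.

\bibitem[GZZ]{GZZ} A.~Gorsky, A.~Zabrodin, A.~Zotov, \emph{Spectrum of quantum
transfer matrices via classical many-body systems}, J. High Energy Phys.
(2014), no.~1, 070.

\bibitem[Gu]{Gu} E.~Gutkin, \emph{Integrable systems with delta-potential},
Duke Math. J. \textbf{49} (1982), 1--21.

\bibitem[HO]{HO} G.\,J.~Heckman, E.\,M.~Opdam, \emph{Yang's system of particles
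and Hecke algebras}, Ann. of Math. (2) \textbf{145} (1997), 139--173.

\bibitem[KP]{KP} S.\,N.~Karp, K.~Purbhoo, \emph{Universal Pl\"ucker coordinates
for the Wronski map and positivity in real Schubert calculus},
arXiv:2309.04645.

\bibitem[K]{K} T.~Kato, \emph{Perturbation Theory for Linear Operators}, second
edition, Springer, 1976.

\bibitem[LL]{LL} E.\,H.~Lieb, W.~Liniger, \emph{Exact analysis of an
interacting Bose gas. I}, Phys. Rev. \textbf{130} (1963), 1605--1616.

\bibitem[M]{M} I.\,G.~Macdonald, \emph{Symmetric Functions and Hall
Polynomials}, second edition, Oxford University Press, 1995.

\bibitem[MTV1]{MTV1} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Schubert
calculus and representations of the general linear group}, J. Amer. Math. Soc.
\textbf{22} (2009), 909--940.

\bibitem[MTV2]{MTV2} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Bethe algebra
of homogeneous XXX Heisenberg model has simple spectrum}, Comm. Math. Phys.
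\textbf{288} (2009), 1--42.

\bibitem[MTV3]{MTV3} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{KZ
characteristic variety as the zero set of classical Calogero--Moser
Hamiltonians}, SIGMA \textbf{8} (2012), 072.

\bibitem[PS]{PS} G.\,P.~Pronko, Yu.\,G.~Stroganov, \emph{Bethe equations `on
the wrong side of the equator'}, J. Phys. A \textbf{32} (1999), 2333--2340.

\bibitem[RS]{RS} S.\,N.\,M.~Ruijsenaars, H.~Schneider, \emph{A new class of
integrable systems and its relation to solitons}, Ann. Physics \textbf{170}
(1986), 370--405.

\bibitem[S]{S} B.~Sutherland, \emph{Further results for the many-body problem
in one dimension}, Phys. Rev. Lett. \textbf{20} (1968), 98--100.

\bibitem[Su]{Su} T.~Suzuki, \emph{Rational and trigonometric degeneration of
the double affine Hecke algebra of type A}, Int. Math. Res. Not. (2005),
no.~37, 2249--2262.

\bibitem[W]{W} G.~Wilson, \emph{Collisions of Calogero--Moser particles and an
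adelic Grassmannian}, Invent. Math. \textbf{133} (1998), 1--41.

\bibitem[Y]{Y} C.\,N.~Yang, \emph{Some exact results for the many-body problem
in one dimension with repulsive delta-function interaction}, Phys. Rev. Lett.
\textbf{19} (1967), 1312--1315.

\bibitem[YY]{YY} C.\,N.~Yang, C.\,P.~Yang, \emph{Thermodynamics of a
one-dimensional system of bosons with repulsive delta-function interaction},
J. Math. Phys. \textbf{10} (1969), 1115--1122.

\end{thebibliography}
\end{document}
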